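\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

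\title{Reflection invariant periodic operators in negative curvature\\ have purely absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a periodic Schr\"odinger operator on the universal cover of a closed negatively curved manifold, of any dimension, has purely absolutely continuous spectrum and locally bounded density of states as soon as it commutes with one reflection. The metric and the bounded potential are otherwise arbitrary. The spectrum is also purely absolutely continuous for every Schr\"odinger operator that is invariant under an infinite irreducible reflection group acting cocompactly on a manifold.
\end{abstract}

\section{Introduction}

The Laplacian of a \emph{closed} Riemannian manifold has discrete spectrum. On an infinite covering space one expects travelling waves instead, that is, absolutely continuous spectrum. The classical tool for proving this is Floquet theory, which needs a virtually abelian deck group. It is therefore unavailable in negative curvature.

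Nachmias \cite{Nac26} recently proved that the graphs of the regular tilings of the hyperbolic plane have no square-integrable eigenfunctions. His proof uses the labeling method of Bordenave, Sen and Vir\'ag \cite{BSV17}. This method rules out atoms and gives a logarithmic modulus of continuity for the spectral measure \cite{Bor26}, but it does not reach absolute continuity, and it is confined to graphs. Bordenave \cite[Section 1]{Bor26} points to both limitations: he notes the lack of methods for absolutely continuous spectrum, and proposes the study of periodic operators on manifolds. In this paper we treat the two problems together, in every dimension, for operators that share the basic symmetry of a regular tiling, namely a reflection.

Let $X$ be a connected manifold of dimension $n\geq2$ with a smooth Riemannian metric. Let $G$ be a discrete group of isometries acting freely and cocompactly, with a bounded fundamental domain $\cD$, and let $V\in L^\infty(X)$ be real and $G$-invariant. The operator
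\[
L=-\Delta+V
\]
is self-adjoint on $L^2(X)$ with domain $H^2(X)$. We write $E_S$ for its spectral projection on a Borel set $S\subset\R$. The {\bf density of states} is the measure
\[
\mu(S)=\Tr(\one_\cD E_S\one_\cD)=\|\one_\cD E_S\|_\HS^2 \, ,
\]
where $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. We call it {\bf locally bounded} if for every $\Lambda>0$ there is $C<\infty$ such that
\begin{equation}\label{eq:lip}
\mu(I)\leq C|I|\qquad\text{for all intervals } I\subset[-\Lambda,\Lambda] \, .
\end{equation}
Since the translates of $\cD$ cover $X$, we have $E_S=0$ whenever $\mu(S)=0$. Hence \eqref{eq:lip} implies that $L$ has neither eigenfunctions nor singular continuous spectrum.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of dimension $n\geq 2$ that admits a metric of negative sectional curvature. Equip $M$ with any smooth Riemannian metric and any real potential $V\in L^\infty(M)$. Suppose that some isometry of $M$, other than the identity, preserves $V$ and fixes a hypersurface pointwise. Then the operator $-\Delta+V$ on the universal cover of $M$ has purely absolutely continuous spectrum, and its density of states is locally bounded.
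\end{theorem}

The metric defining $\Delta$ need not be negatively curved, and there is no restriction on the energy or on the size of $V$. Closed hyperbolic manifolds with such a symmetry exist in every dimension \cite{Mil76}. A cocompact lattice in $\operatorname{Isom}(\bH^n)$ has a torsion-free normal subgroup of finite index, so Theorem \ref{thm:main} contains the following.

\begin{corollary}\label{cor:tiling}
Consider a smooth metric and a bounded real potential on $\bH^n$, both invariant under a cocompact lattice that contains a reflection, for instance the symmetry group of a regular tiling by compact polytopes. Then $-\Delta+V$ has purely absolutely continuous spectrum and locally bounded density of states.
\end{corollary}

Negative curvature can be traded for more reflections. By a {\bf reflection} of $X$ we mean an isometric involution whose fixed set, its {\bf mirror}, is a connected hypersurface that disconnects $X$. A reflection exchanges the two sides of its mirror. If $X$ is simply connected, then every closed connected hypersurface separates, so every nontrivial isometry that fixes a hypersurface pointwise is a reflection. A discrete cocompact group generated by reflections is a finitely generated Coxeter group whose Coxeter generators are reflections of $X$; see \cite[Chapter 10]{Dav08}. It is linear, so it has a torsion-free subgroup $G$ of finite index, which we use to define $\mu$.

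\begin{theorem}\label{thm:coxeter}
Let $W$ be a discrete cocompact group of isometries of $X$ that is generated by reflections and preserves $V$. If $W$ is an infinite irreducible Coxeter group, then $L$ has purely absolutely continuous spectrum. If moreover $W$ is not affine, then the density of states is locally bounded.
\end{theorem}

To exclude eigenfunctions alone, almost nothing is needed of the group.

\begin{theorem}\label{thm:point}
Let $\Gamma$ be a discrete, cocompact and virtually torsion-free group of isometries of $X$ that preserves $V$. If $\Gamma$ contains infinitely many reflections, then $L$ has no nonzero square-integrable eigenfunction.
\end{theorem}

\subsection{Remarks}

\begin{remark}
On $\R^n$ with the flat metric, absolute continuity for periodic potentials goes back to Thomas \cite{Tho73}. Variable metrics in dimension $n\geq3$ are much harder; see the survey \cite[Section 6]{Kuc16}. The closest earlier result to ours is Friedlander's theorem \cite{Fri02}, which allows a variable periodic metric on $\R^n$ provided that the operator is even in one coordinate. The idea of exploiting a reflection through Dirichlet and Neumann data on its mirror is his. His proof rests on Floquet theory. The affine case of Theorem \ref{thm:coxeter} is essentially his theorem, and Theorem \ref{thm:point} gives another proof of the absence of eigenfunctions in that case.
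\end{remark}

\begin{remark}
Periodic operators with general deck groups were studied in \cite{KOS89,BS92}, with an emphasis on the spectrum as a set. On Hadamard manifolds, identities of Rellich type exclude eigenfunctions under quantitative hypotheses on the curvature \cite{DG92}, while negative curvature alone does not exclude them \cite{Don90}. In dimension $n\geq 3$ we know of no earlier result that determines the spectral type at all energies for the operators of Theorem \ref{thm:main}, apart from homogeneous cases such as the Laplacian of $\bH^n$.
\end{remark}

\begin{remark}
Theorems \ref{thm:coxeter} and \ref{thm:point} fail if the group does not act by reflections. Let $X\cong\mathrm{PSL}_2(\R)$ be the unit tangent bundle of $\bH^2$ with the Sasaki metric. The symmetry group of any regular tiling acts on it properly, cocompactly and isometrically, but the Coxeter generators fix sets of codimension two. The Laplacian of $X$ has square-integrable eigenfunctions, given by matrix coefficients of the discrete series. Compare the examples in \cite{KOS89}.

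The theorems also fail for graphs. The truncated heptagonal tiling is invariant under a cocompact reflection group and has finitely supported eigenfunctions \cite[Section 1.1]{Nac26}. What the graph lacks is unique continuation.
\end{remark}

\begin{remark}
The bound \eqref{eq:lip} has no analogue for affine groups in general. It already fails at the bottom of the spectrum of a flat cylinder. In the hyperbolic setting it holds at all energies, including the edges of any spectral gaps. It gives $\|\one_BE_I\|^2\leq C|I|$ for every bounded set $B$. By Kato's theory of smooth operators \cite[Theorem XIII.25]{RS78}, it follows that
\[
\int_\R\|\one_Be^{-itL}u\|^2\,dt\leq C_{B,\Lambda}\|u\|^2\qquad\text{for all } u\in\operatorname{ran}E_{[-\Lambda,\Lambda]} \, .
\]
Section \ref{sec:covers} gives a consequence for eigenvalue multiplicities on finite covers of $M$.
\end{remark}

\begin{remark}
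We do not remove the symmetry hypothesis from Theorem \ref{thm:main}. For infinite reducible reflection groups we exclude eigenfunctions, by Theorem \ref{thm:point}, but we do not exclude singular continuous spectrum.
\end{remark}

\subsection{About the proof}

Consider first an eigenspace $\cE=\ker(L-\lambda)$. A reflection commutes with $L$, so the even and odd parts of an eigenfunction are again eigenfunctions. Green's formula on one side of the mirror $\ell$ then gives
\[
\int_\ell \overline w\,\partial_\nu u=0\qquad\text{for all } u,w\in\cE \, .
\]
If $\cR$ is a region bounded by complete mirrors, we deduce that the form $\int_\cR|\nabla u|^2+(V-\lambda)|u|^2$ vanishes identically on $\cE$. But this form is positive on rapidly oscillating functions. If the stabilizer $J$ of $\cR$ acts cocompactly on $\cR$, the slowly oscillating functions on $\cR$ have finite von Neumann dimension over $J$. By unique continuation, so does $\cE$. This is impossible when $J$ has infinite index in $G$ and $\cE\neq0$. Thus, as in \cite{BSV17,Nac26}, we count dimensions, but over a thin subgroup rather than over the whole group.

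Now let $\cE$ be the spectral subspace of an interval $I$, and suppose that $\mu(I)$ is much larger than $|I|$. The integral over $\ell$ is no longer zero, but it is at most $|I|\,\|u\|\,\|w\|$, whereas the natural local size of $\cE$ is $\mu(I)$. This is an instance of the principle that commutators are negligible on singular spectrum, which goes back to Putnam and Kato \cite{Put67,Kat68}; see \cite{CS16} for its use in free probability. We show that the argument survives with errors: there is a subspace $\cP\subset\cE$, of $J$-dimension bounded \emph{independently of $I$}, that carries almost all of $\cE$ on any fixed bounded set.

Comparing dimensions no longer gives a contradiction, since the approximation is only local. We replace it with a ping-pong argument. There is a half-space $U$, bounded by a mirror, whose $J$-translates are disjoint. Seen from $U$, the space $\cP$ has bounded Hilbert--Schmidt norm in the ordinary sense. The half-space and its reflection cover $X$, so boundedly many vectors carry a definite part of $\cE$ on an arbitrarily large bounded set. Nonamenability forbids this.

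\subsection{AI statement}
The arguments and the text of this paper were produced by an AI model. No step relies on a computer calculation.

\subsection{Organization}
Section \ref{sec:criterion} states a geometric criterion for \eqref{eq:lip}, and reduces both the criterion and Theorem \ref{thm:point} to Proposition \ref{prop:key}. That proposition is proved in Section \ref{sec:key}. In Section \ref{sec:independent} we verify the criterion in negative curvature and for Coxeter groups. Section \ref{sec:covers} treats finite covers.

\section{Walls, cells and a criterion}\label{sec:criterion}

In this section and the next, $\Gamma$ is a discrete cocompact group of isometries of $X$ that preserves $V$, and $G$ is a torsion-free normal subgroup of finite index. In particular $G$ acts freely. Passing to a subgroup of finite index multiplies $\mu$ by a constant, so the choice of $G$ is immaterial.

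Fix a reflection $\sigma\in\Gamma$ with mirror $\ell_0$. The {\bf walls} are the hypersurfaces $\gamma\ell_0$ with $\gamma\in G$. Each is the mirror of a reflection $\gamma\sigma\gamma^{-1}\in\Gamma$. A reflection is determined by its mirror, so an isometry preserves a wall if and only if it commutes with the corresponding reflection. The {\bf cells} are the components of the complement of the union of the walls. The following observation is classical; compare \cite{Mil76}.

\begin{lemma}\label{lem:cells}
The walls form a locally finite family, and distinct walls are disjoint. Furthermore:
\begin{enumerate}[(i)]
\item The graph $\cT$ whose vertices are the cells, and whose edges are the walls between them, is a tree.
\item There are finitely many $G$-orbits of cells. If $\cR$ is a cell and $J$ is its stabilizer in $G$, then $J\backslash\overline\cR$ is a compact manifold with boundary. Each boundary component has the form $K\backslash\ell$, where $\ell$ is a wall bounding $\cR$ and $K$ is its stabilizer in $J$.
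\end{enumerate}
\end{lemma}

\begin{proof}
Local finiteness holds because $\Gamma$ acts properly. If $\sigma_1,\sigma_2$ are the reflections in two walls, then $\sigma_1\sigma_2\in G$, since $\sigma_1$ and $\sigma_2$ have the same image of order two in $\Gamma/G$. If the walls meet, then $\sigma_1\sigma_2$ has a fixed point, so it is trivial and the walls coincide.

Each wall is connected and two-sided, so it borders exactly two cells. The graph $\cT$ is connected because $X$ is, and each edge disconnects it because each wall disconnects $X$. This proves (i). The walls project to a closed embedded hypersurface in $G\backslash X$. Cutting along it gives a compact manifold with boundary whose components are the quotients $J\backslash\overline\cR$, one for each orbit of cells. This proves (ii).
\end{proof}

\begin{definition}
Two distinct walls are {\bf independent} if the identity is the only element of $G$ that preserves each of them.
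\end{definition}

Our criterion is the following.

\begin{theorem}\label{thm:criterion}
If $G$ is nonamenable and there are two independent walls, then the density of states of $L$ is locally bounded.
\end{theorem}

\begin{theorem}\label{thm:independent}
In each of the following cases one can choose $\Gamma$, $G$ and $\sigma$ so that $G$ is nonamenable and there are two independent walls.
\begin{enumerate}[(a)]
\item $X$ is the universal cover of a manifold $M$ as in Theorem \ref{thm:main}.
\item $X$ and $W$ are as in Theorem \ref{thm:coxeter}, with $W$ infinite, irreducible and not affine.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:coxeter}]
Theorems \ref{thm:criterion} and \ref{thm:independent} give everything except the affine case of Theorem \ref{thm:coxeter}. In that case $W$ has a subgroup $\Z^d$ of finite index. By Floquet theory, $L$ is a direct integral over a $d$-dimensional torus of an analytic family of self-adjoint elliptic operators on the closed manifold $\Z^d\backslash X$. A direct integral of an analytic family with compact resolvents has no singular continuous spectrum \cite{FS06}. An infinite Coxeter group has infinitely many reflections, so Theorem \ref{thm:point} excludes eigenfunctions.
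\end{proof}

Theorems \ref{thm:point} and \ref{thm:criterion} both come from a single estimate. For a subgroup $J\leq G$ and a closed $J$-invariant subspace $\cP\subset L^2(X)$ with orthogonal projection $P$, the von Neumann dimension of $\cP$ is
\[
\dim_J\cP=\|\one_\cF P\|_\HS^2 \, ,
\]
where $\cF$ is any measurable fundamental domain for $J$. In particular $\mu(I)=\dim_G\operatorname{ran}E_I$.

\begin{proposition}\label{prop:key}
Fix $\Lambda>0$ and a cell $\cR$ with stabilizer $J$. There is a number $n_0\geq1$ with the following property. For every interval $I\subset[-\Lambda,\Lambda]$, possibly a single point, we have $\mu(I)<\infty$, and there is a decomposition $E_I=P+Q$ into orthogonal projections commuting with $J$ such that
\begin{enumerate}[(i)]
\item $\dim_J\operatorname{ran}P\leq n_0$;
\item for every bounded set $B\subset X$ and every $\eps>0$,
\[
\|\one_BQ\|_\HS^2\leq\eps\,\mu(I)+C_{B,\eps}|I| \, ,
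\]
where $C_{B,\eps}$ does not depend on $I$.
\end{enumerate}
\end{proposition}

We postpone the proof to Section \ref{sec:key} and first draw the consequences.

\subsection{Proof of Theorem \ref{thm:point}}

By cocompactness the reflections in $\Gamma$ fall into finitely many conjugacy classes under $G$. We may thus choose $\sigma$ so that there are infinitely many walls. By Lemma \ref{lem:cells} there are then infinitely many cells in finitely many orbits, so some cell $\cR$ has a stabilizer $J$ of infinite index in $G$.

Apply Proposition \ref{prop:key} to this cell and to $I=\{\lambda\}$. Since $|I|=0$, part (ii) gives $Q=0$. A fundamental domain for $J$ is a union of $[G:J]$ translates of $\cD$, so part (i) gives
\[
[G:J]\cdot\mu(\{\lambda\})=\dim_J\ker(L-\lambda)\leq n_0 \, .
\]
Hence $\mu(\{\lambda\})=0$. \qed

\subsection{Proof of Theorem \ref{thm:criterion}}

We need one consequence of each of the two hypotheses.

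\begin{lemma}\label{lem:halfspace}
If there are two independent walls, then there are a cell $\cR$ with stabilizer $J$, and a side $U$ of some wall, such that the sets $jU$, $j\in J$, are pairwise disjoint.
\end{lemma}

\begin{proof}
View the independent walls $\ell_1,\ell_2$ as edges of the tree $\cT$. Let $\cR$ be the endpoint of $\ell_1$ that is farther from $\ell_2$, and let $U$ be the side of $\ell_2$ that does not contain $\cR$. For $j\in J$, the edges $\ell_2$ and $j\ell_2$ are at the same distance from $\cR$. If they are different, the branches of $\cT$ beyond them are disjoint, so $jU\cap U=\emptyset$. If they are equal, then $j$ fixes the path from $\cR$ to $\ell_2$. This path starts with $\ell_1$, so $j$ preserves both walls and is the identity.
\end{proof}

\begin{lemma}\label{lem:kesten}
Suppose that $G$ is nonamenable and let $\rho>0$. There is a function $f:X\to[0,1]$ of bounded support such that, for every bounded interval $I$,
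\[
\|E_I\sqrt f\|_\HS^2=\mu(I)\qquad\text{and}\qquad\|E_I\sqrt f\|^2\leq\rho\,\mu(I) \, .
\]
\end{lemma}

\begin{proof}
By Kesten's theorem \cite{Kes59}, some finitely supported probability measure $p$ on $G$ has convolution norm at most $\rho$ on $\ell^2(G)$. Put $f=\sum_\gamma p(\gamma)\one_{\gamma\cD}$ and $T=E_I\one_\cD E_I$. Then $T\geq0$, $\Tr T=\mu(I)$ and
\[
E_IfE_I=\sum_{\gamma\in G}p(\gamma)\,\gamma T\gamma^{-1} \, .
\]
Taking traces gives the equality. The action of $G$ on Hilbert--Schmidt operators by conjugation is the diagonal action on $L^2(X\times X)$, which is a multiple of the regular representation. Therefore
\[
\|E_I\sqrt f\|^2=\|E_IfE_I\|\leq\|E_IfE_I\|_\HS\leq\rho\|T\|_\HS\leq\rho\Tr T \, . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Fix $\Lambda$. Take $\cR$, $J$ and $U$ from Lemma \ref{lem:halfspace}, then $n_0$ from Proposition \ref{prop:key}, and then $f$ from Lemma \ref{lem:kesten} with $\rho=1/(16n_0)$. Let $\sigma'\in\Gamma$ be the reflection in the wall $\partial U$. Put $f_1=f$ and $f_2=f\circ\sigma'$, and let $B$ be a bounded set containing both supports. None of these choices depends on $I$. Since $\sigma'$ commutes with $L$, the conclusion of Lemma \ref{lem:kesten} holds for $f_2$ as well.

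Let $I\subset[-\Lambda,\Lambda]$ be an interval, and write $m=\mu(I)$ and $E=E_I=P+Q$. The sets $U$ and $\sigma'U$ partition $X$ up to a null set. Conjugating the part that belongs to $\sigma'U$ by $\sigma'$, we get
\begin{equation}\label{eq:twohalves}
m=\|E\sqrt f\|_\HS^2=\|\one_UE\sqrt{f_1}\|_\HS^2+\|\one_UE\sqrt{f_2}\|_\HS^2 \, .
\end{equation}
The translates of $U$ under $J$ are disjoint, so $U$ is contained in a fundamental domain for $J$. Hence $\|\one_UP\|_\HS^2\leq n_0$. Using $E=PE+Q$ and Proposition \ref{prop:key}(ii) with $\eps=1/16$, we obtain for $i=1,2$
\[
\|\one_UE\sqrt{f_i}\|_\HS^2\leq2\|\one_UP\|_\HS^2\,\|E\sqrt{f_i}\|^2+2\|Q\one_B\|_\HS^2\leq\frac m8+\frac m8+2C_{B,1/16}|I| \, .
\]
Now \eqref{eq:twohalves} gives $m\leq m/2+4C_{B,1/16}|I|$. Since $m$ is finite, \eqref{eq:lip} follows.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

Throughout this section $\Lambda$, $\cR$ and $J$ are fixed, and $I\subset[-\Lambda,\Lambda]$ is an interval with midpoint $\lambda$. We write
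\[
E=E_I,\qquad\cE=\operatorname{ran}E,\qquad m=\mu(I) \, .
\]
Constants denoted by $C$ may depend on the fixed data and on their subscripts, but never on $I$. Note that $\|(L-\lambda)E\|\leq|I|/2$.

\subsection{Traces and local estimates}

We recall the facts on von Neumann traces that we use; see \cite{Ati76} and \cite[Chapter 1]{Luc02}. Let a group $K$ act freely, properly and isometrically on a Riemannian manifold $Y$, possibly with boundary, with fundamental domain $\cF$. A {\bf $K$-module} is a closed invariant subspace of the square-integrable functions or vector fields on such a manifold. If $T$ is a bounded equivariant operator from a $K$-module $\cA$ into a $K$-module on $Y$, and $(u_k)$ is an orthonormal basis of $\cA$, put
\[
\|T\|_K^2=\|\one_\cF T\|_\HS^2=\sum_k\int_\cF|Tu_k|^2 \, .
\]
The dimension $\dim_K\cA$ is $\|P_\cA\|_K^2$, where $P_\cA$ is the orthogonal projection on $\cA$. For an equivariant operator $T$ from a module on $Y$ to itself, write $\Tr_KT=\Tr(\one_\cF T\one_\cF)$. The following hold for bounded equivariant operators.
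\begin{enumerate}[(T1)]
\item $\|T^*\|_K=\|T\|_K$ and $\|RTS\|_K\leq\|R\|\,\|T\|_K\,\|S\|$. If $\|Su\|\leq\|Tu\|$ for all $u$, then $\|S\|_K\leq\|T\|_K$.
\item $\dim_K\overline{T\cA}\leq\dim_K\cA$, with equality if $T$ is injective on $\cA$.
\item If $\|S\|_K$ and $\|T\|_K$ are finite, then $\Tr_K(ST)=\Tr_K(TS)$ and $|\Tr_K(ST)|\leq\|S\|_K\|T\|_K$.
\end{enumerate}

The next lemma says that slowly oscillating functions have finite dimension.

\begin{lemma}\label{lem:rellich}
Suppose that $K\backslash Y$ is compact and let $\delta>0$. There is a $K$-module $\cL\subset L^2(Y)$ with $\dim_K\cL<\infty$ such that $\|v\|\leq\delta\|\nabla v\|$ for every $v\in H^1(Y)$ orthogonal to $\cL$.
\end{lemma}

\begin{proof}
Lift a smooth triangulation of $K\backslash Y$ to $Y$. On each top-dimensional simplex take the Neumann eigenfunctions with eigenvalue at most $\delta^{-2}$, extended by zero, and let $\cL$ be their closed span. There are finitely many orbits of simplices and finitely many such eigenfunctions on each, so $\dim_K\cL<\infty$. If $v\perp\cL$, the inequality holds on every simplex, and we sum its squares.
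\end{proof}

Every $u\in\operatorname{ran}E_{[-\Lambda,\Lambda]}$ satisfies $\|\nabla u\|^2\leq(\Lambda+\|V\|_\infty)\|u\|^2$. Apply Lemma \ref{lem:rellich} to $G$ and $X$ with a small $\delta$. Then $P_\cL$ is injective on this spectral subspace, so by (T2)
\begin{equation}\label{eq:finite}
m\leq\mu([-\Lambda,\Lambda])<\infty \, .
\end{equation}

\begin{lemma}\label{lem:local}
For every orthonormal family $(u_k)$ in $\cE$ and every bounded open set $B\subset X$,
\[
\sum_k\|u_k\|_{H^2(B)}^2\leq C_B\,m\qquad\text{and}\qquad\sum_k\|(L-\lambda)u_k\|_{L^2(B)}^2\leq C_B\,|I|^2m \, .
\]
\end{lemma}

\begin{proof}
Finitely many translates of $\cD$ cover $B$, so $\sum_k\|u_k\|_{L^2(B)}^2\leq\|\one_BE\|_\HS^2\leq C_Bm$. Similarly, the second sum in the statement is at most
\[
\|\one_B(L-\lambda)E\|_\HS^2\leq\|\one_BE\|_\HS^2\,\|(L-\lambda)E\|^2\leq C_B|I|^2m \, .
\]
These two bounds on a neighborhood of $\overline B$, together with the interior elliptic estimate, give the $H^2$ bound.
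\end{proof}

\subsection{One wall}

Let $\ell$ be a wall bounding $\cR$, let $K$ be its stabilizer in $J$, and let $\nu$ be the unit normal pointing out of $\cR$. By Lemma \ref{lem:cells}, $K\backslash\ell$ is compact. Define the Dirichlet and Neumann traces
\[
D,N:\cE\to L^2(\ell),\qquad Du=u|_\ell,\qquad Nu=\partial_\nu u|_\ell \, .
\]
Since $\cE\subset H^2(X)$, the trace theorem shows that $D$, $N$ and $\nabla_\ell D$ are bounded $K$-equivariant operators. Here $\nabla_\ell$ is the gradient along $\ell$. The trace theorem near a bounded fundamental domain for $K$ in $\ell$, together with Lemma \ref{lem:local}, gives
\begin{equation}\label{eq:DN}
\|D\|_K^2+\|\nabla_\ell D\|_K^2+\|N\|_K^2\leq Cm \, .
\end{equation}
The reflection makes the product of $D^*$ and $N$ much smaller than one would expect from this.

\begin{lemma}\label{lem:reflection}
$\|D^*N\|\leq|I|$.
\end{lemma}

\begin{proof}
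Let $\sigma_\ell\in\Gamma$ be the reflection in $\ell$, and for $u\in\cE$ put $u^\pm=\frac12(u\pm u\circ\sigma_\ell)$. Since $\sigma_\ell$ commutes with $L$, we have $u^\pm\in\cE$ and $\|u^\pm\|\leq\|u\|$. Odd functions vanish on $\ell$, and even functions have zero normal derivative there. Let $X_\ell$ be the side of $\ell$ that contains $\cR$. For $u,w\in\cE$, Green's formula on $X_\ell$ gives
\begin{align*}
\int_\ell Nu\,\overline{Dw}
&=\int_\ell\Big(\partial_\nu u^-\,\overline{w^+}-u^-\,\overline{\partial_\nu w^+}\Big)\\
&=\int_{X_\ell}\Big(u^-\,\overline{(L-\lambda)w^+}-\big((L-\lambda)u^-\big)\,\overline{w^+}\Big) \, .
\end{align*}
The formula is valid because $C_c^\infty(X)$ is dense in $H^2(X)$. Each of the two terms on the right is at most $\frac12|I|\,\|u\|\,\|w\|$ in absolute value.
\end{proof}

We now turn this bound on the operator norm into a bound on traces.

\begin{lemma}\label{lem:wall}
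For every $\eps>0$ and every orthogonal projection $Q$ on $\cE$ that commutes with $K$,
\[
|\Tr_K(NQD^*)|\leq\eps m+C_\eps|I| \, .
\]
The constant $C_\eps$ does not depend on $Q$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:rellich} to $K$ and $\ell$ with a parameter $\delta>0$. We obtain a module $\cL'\subset L^2(\ell)$ of finite dimension $d_\delta$, which does not depend on $I$. Let $F$ be the orthogonal projection of $\cE$ on the closure of $D^*\cL'$. By (T2), $\|F\|_K^2\leq d_\delta$.

If $u\in\cE$ and $Fu=0$, then $Du\perp\cL'$, so $\|Du\|\leq\delta\|\nabla_\ell Du\|$. By (T1) and \eqref{eq:DN},
\[
\|D(1-F)\|_K\leq\delta\|\nabla_\ell D(1-F)\|_K\leq C\delta\sqrt m \, .
\]
Hence, by (T3),
\[
|\Tr_K(NQ(1-F)D^*)|\leq\|N\|_K\,\|D(1-F)\|_K\leq C\delta m \, .
\]
For the remaining part we use (T3) and Lemma \ref{lem:reflection}:
\[
|\Tr_K(NQFD^*)|=|\Tr_K(F\cdot FD^*NQ)|\leq\|F\|_K^2\,\|D^*N\|\leq d_\delta|I| \, .
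\]
Add the two bounds and choose $\delta$ so that $C\delta\leq\eps$.
\end{proof}

\subsection{One cell}

We can now define the decomposition of $E$. Apply Lemma \ref{lem:rellich} to $J$ and $\overline\cR$ with
\[
\delta^{-2}=\Lambda+\|V\|_\infty+1 \, .
\]
Regard the resulting module $\cL$ as a subspace of $L^2(X)$, extending its functions by zero. Put $n_0=\max(1,\dim_J\cL)$. This number does not depend on $I$. Let $P$ be the orthogonal projection on the closure of $E\cL$, and let $Q=E-P$. Both commute with $J$, and part (i) of Proposition \ref{prop:key} follows from (T2).

Let $(u_k)$ be an orthonormal basis of $\operatorname{ran}Q$, and let $\cF$ be a bounded fundamental domain for $J$ in $\overline\cR$.

\begin{lemma}\label{lem:cell}
For every $\eps>0$,
\[
\sum_k\int_\cF|u_k|^2\leq\eps m+C_\eps|I| \, .
\]
\end{lemma}

\begin{proof}
If $u\in\operatorname{ran}Q$ and $v\in\cL$, then $\langle u,v\rangle=\langle u,Ev\rangle=0$. Thus $\|u\|_{L^2(\cR)}\leq\delta\|\nabla u\|_{L^2(\cR)}$ for all $u\in\operatorname{ran}Q$. By (T1), applied to the $J$-equivariant maps $u\mapsto u|_\cR$ and $u\mapsto\delta\nabla u|_\cR$,
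\[
\sum_k\int_\cF|u_k|^2\leq\delta^2\sum_k\int_\cF|\nabla u_k|^2 \, .
\]
By the choice of $\delta$, this implies
\begin{equation}\label{eq:coercive}
\sum_k\int_\cF|u_k|^2\leq\sum_k\int_\cF\Big(|\nabla u_k|^2+(V-\lambda)|u_k|^2\Big) \, .
\end{equation}

Consider the vector field $Z=\sum_k\overline{u_k}\,\nabla u_k$. By Lemma \ref{lem:local} the series converges in $W^{1,1}_{\mathrm{loc}}$, and
\[
\operatorname{div}Z=\sum_k\Big(|\nabla u_k|^2+(V-\lambda)|u_k|^2-\overline{u_k}\,(L-\lambda)u_k\Big) \, .
\]
The field $Z$ does not depend on the choice of the basis. Every element of $J$ maps $(u_k)$ to another orthonormal basis of $\operatorname{ran}Q$, so $Z$ is $J$-invariant. We may therefore apply the divergence theorem on the compact manifold $J\backslash\overline\cR$. Its boundary has finitely many components $K_i\backslash\ell_i$. If $D_i,N_i$ are the traces on $\ell_i$, then the flux through the $i$-th component is
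\[
\sum_k\int_{K_i\backslash\ell_i}N_iu_k\,\overline{D_iu_k}=\Tr_{K_i}(N_iQD_i^*) \, .
\]
It follows that the right side of \eqref{eq:coercive} equals
\[
\sum_i\Tr_{K_i}(N_iQD_i^*)+\sum_k\int_\cF\overline{u_k}\,(L-\lambda)u_k \, .
\]
Lemma \ref{lem:wall} applies to each term of the first sum, because $K_i\leq J$. By Cauchy--Schwarz and Lemma \ref{lem:local}, the second sum is at most $C|I|m$ in absolute value. By \eqref{eq:finite}, this is at most $C|I|$.
\end{proof}

\subsection{From one cell to the whole space}

We use the unique continuation theorem in the following form: if $u\in H^2_{\mathrm{loc}}$ satisfies $|\Delta u|\leq C|u|$ on a connected open set and vanishes on a nonempty open subset, then $u=0$. See \cite{Aro57} and \cite[Theorem 17.2.6]{Hor85}.

\begin{lemma}\label{lem:ucp}
Let $B'\subset X$ be bounded, open and connected. Let $B_0\subset B'$ be open and nonempty, and let $\overline B\subset B'$. For every $\eps>0$ there is $C_\eps$ such that, for all $|\lambda|\leq\Lambda$ and all $u\in H^2(X)$,
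\[
\|u\|_{L^2(B)}^2\leq\eps\|u\|_{L^2(B')}^2+C_\eps\Big(\|u\|_{L^2(B_0)}^2+\|(L-\lambda)u\|_{L^2(B')}^2\Big) \, .
\]
\end{lemma}

\begin{proof}
If not, there are $v_j\in H^2(X)$ and $\lambda_j\to\lambda_\infty$ with
\[
\|v_j\|_{L^2(B)}=1,\quad\|v_j\|_{L^2(B')}^2\leq\eps^{-1},\quad\|v_j\|_{L^2(B_0)}\to0,\quad\|(L-\lambda_j)v_j\|_{L^2(B')}\to0 \, .
\]
The sequence is bounded in $H^2_{\mathrm{loc}}(B')$, so a subsequence converges in $L^2_{\mathrm{loc}}(B')$. Its limit $v$ solves $Lv=\lambda_\infty v$ in $B'$, vanishes on $B_0$, and has norm one on $B$. This contradicts unique continuation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
It remains to prove (ii). Choose the fundamental domain $\cF$ so that it contains an open ball $B_0$. Given a bounded set $B$, let $B'$ be an open ball containing $B_0$ and $\overline B$. Apply Lemma \ref{lem:ucp} with a parameter $\eps_1$ to each $u_k$ and sum over $k$. By Lemmas \ref{lem:local} and \ref{lem:cell}, for every $\eps_2>0$,
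\[
\|\one_BQ\|_\HS^2=\sum_k\|u_k\|_{L^2(B)}^2\leq\eps_1C_{B'}m+C_{\eps_1}\Big(\eps_2m+C_{\eps_2}|I|+C_{B'}|I|^2m\Big) \, .
\]
First choose $\eps_1$ with $\eps_1C_{B'}\leq\eps/2$, and then $\eps_2$ with $C_{\eps_1}\eps_2\leq\eps/2$. Finally $|I|^2m\leq C|I|$ by \eqref{eq:finite}.
\end{proof}

\section{Proof of Theorem \ref{thm:independent}}\label{sec:independent}

\subsection{Negative curvature}

Let $G=\pi_1(M)$ act on the universal cover $X$. Since $M$ admits a metric of negative curvature, $G$ is torsion-free, it contains a free group of rank two, and the centralizer of every nontrivial element is infinite cyclic; see \cite[Chapter III.$\Gamma$]{BH99}. In particular $G$ is nonamenable.

Let $\iota$ be the given isometry of $M$ and let $x$ be a point of the hypersurface that it fixes. An isometry of a connected manifold is determined by its value and differential at one point. So the differential of $\iota$ at $x$ is a linear reflection, and $\iota$ is an involution. Let $\sigma$ be the lift of $\iota$ that fixes a chosen lift of $x$. It fixes a hypersurface of the simply connected manifold $X$, so it is a reflection. The group $\Gamma=G\cup G\sigma$ is discrete, preserves $V$, and contains $G$ as a normal subgroup.

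We claim that $\sigma$ does not commute with all of $G$. Let $d_0$ be the distance on $X$ lifted from a negatively curved metric on $M$. If $\sigma$ commuted with $G$, the continuous function $d_0(y,\sigma y)$ would be $G$-invariant, and hence bounded. Moving along the unique $d_0$-geodesic from $y$ to $\sigma y$ would then give a proper homotopy from the identity to $\sigma$. This is impossible, because $\sigma$ reverses the orientation of $X$.

Choose $\gamma\in G$ with $\sigma'=\gamma\sigma\gamma^{-1}\neq\sigma$. Then $w=\sigma\sigma'$ is a nontrivial element of $G$, and its centralizer $A$ in $G$ is infinite cyclic. Since $\sigma w\sigma=w^{-1}$, conjugation by $\sigma$ preserves $A$ and acts on it by inversion. An element of $G$ that preserves both $\ell_0$ and $\gamma\ell_0$ commutes with $\sigma$ and $\sigma'$. It therefore lies in $A$ and equals its own inverse, so it is trivial. Thus $\ell_0$ and $\gamma\ell_0$ are independent. This proves (a).

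\subsection{Coxeter groups}

Take $\Gamma=W$, and let $G$ be any torsion-free normal subgroup of finite index. An infinite irreducible Coxeter group that is not affine contains a free group of rank two \cite{dlH87}, so $G$ is nonamenable.

Independence of two walls is a statement about centralizers in $W$, so we may verify it on the Davis complex $\Sigma$ of $W$. This is a proper CAT(0) space on which $W$ acts properly and cocompactly. The fixed set of each reflection is closed and convex, and separates $\Sigma$; see \cite[Chapters 5 and 12]{Dav08}. By Caprace and Fujiwara \cite{CF10}, our hypotheses imply that $W$ contains a rank one isometry $w$, that is, an element with an axis $c:\R\to\Sigma$ that does not bound a flat half-plane. Replacing $w$ by a power, we may assume that $w\in G$.

We use two properties of rank one isometries \cite[Lemmas III.3.1 and III.3.3]{Bal95}. Neighborhoods are taken in the visual compactification $\overline\Sigma$.
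\begin{enumerate}[(R1)]
\item There are a number $r$ and neighborhoods $O_\pm$ of $c(\pm\infty)$ such that every geodesic from $O_-$ to $O_+$ meets the ball of radius $r$ about $c(0)$.
\item For any neighborhoods $O_\pm$ of $c(\pm\infty)$ and all large $k$, we have $w^{k}(\overline\Sigma\setminus O_-)\subset O_+$ and $w^{-k}(\overline\Sigma\setminus O_+)\subset O_-$.
\end{enumerate}

The number of reflections whose fixed sets separate two chambers of $\Sigma$ is the word distance between the chambers, and each point is fixed by boundedly many reflections. Hence, for large $t$, there is a reflection $\sigma$ whose fixed set $Y\subset\Sigma$ strictly separates $c(0)$ from $c(t)$. The axis meets $Y$ at a point $c(s)$ with $0<s<t$. Neither of the two rays of $c$ starting at $c(s)$ is contained in $Y$. Since $Y$ is closed and convex, neither $c(+\infty)$ nor $c(-\infty)$ lies in its closure.

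We may thus shrink the neighborhoods in (R1) so that they are disjoint from $Y$. By (R2), for large $k$ the sets $Y_\pm=w^{\pm k}Y$ satisfy $Y_\pm\subset O_\pm$. Fix a geodesic segment from $Y_-$ to $Y_+$. An element of $W$ that preserves both $Y_-$ and $Y_+$ maps it to another such segment, which by (R1) meets a fixed ball. Since the action is proper, there are only finitely many such elements.

Now return to $X$, and let $\ell_0$ be the mirror of $\sigma$. The elements of $G$ that preserve both walls $w^{\pm k}\ell_0$ commute with the two reflections $w^{\pm k}\sigma w^{\mp k}$, so they preserve $Y_-$ and $Y_+$. They therefore form a finite subgroup of $G$, which is trivial. The two walls are distinct, since otherwise $w^{2k}$ would preserve both. Hence they are independent. This proves (b). \qed

\section{Finite covers}\label{sec:covers}

Because \eqref{eq:lip} holds at all scales, it limits the clustering of eigenvalues on closed manifolds. The covers in the next statement need not be normal or have any symmetry.

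\begin{corollary}\label{cor:covers}
Let $M$ and $V$ be as in Theorem \ref{thm:main} and let $\Lambda>0$. There is $C<\infty$ with the following property. If $M'\to M$ is a cover of finite degree $d$ and injectivity radius at least $R\geq1$, then each interval of length $1/R$ in $[-\Lambda,\Lambda]$ contains at most $Cd/R$ eigenvalues of $-\Delta+V$ on $M'$, counted with multiplicity.
\end{corollary}

\begin{proof}
Adding a constant to $V$ and enlarging $\Lambda$, we may assume that $V\geq1$ and that the interval is $[s^2,s^2+1/R]$ with $1\leq s\leq\sqrt\Lambda$. Let $\psi\geq0$ be an even Schwartz function that is at least $1$ on $[-1,1]$ and whose Fourier transform is supported in $[-\frac12,\frac12]$. Put
\[
h(t)=\psi(R(t-s))+\psi(R(t+s)) \, .
\]
Write $L'$ for the operator on $M'$. The number of eigenvalues in the interval is at most $\Tr h(\sqrt{L'})$. The operator $h(\sqrt{L'})$ is a superposition of the operators $\cos(t\sqrt{L'})$ with $|t|\leq R/2$. By finite propagation speed, its compression to any small ball is the same as on the universal cover. Hence
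\[
\Tr h(\sqrt{L'})=d\int h(\sqrt\lambda)\,d\mu(\lambda) \, .
\]
By \eqref{eq:lip}, the integral over $[1,(\sqrt\Lambda+1)^2]$ is $O(1/R)$. The rest is also $O(1/R)$, because $\psi$ decays rapidly and $\mu$ grows polynomially. The latter follows from the heat kernel bound $\int e^{-t\lambda}d\mu(\lambda)\leq Ct^{-n/2}$ for $0<t\leq1$.
\end{proof}

\end{document}
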